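\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{prob}[thm]{Problem}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Ch}{\widehat{\mathbb C}}
\newcommand{\D}{\mathbb D}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cc}{\mathbf c}
\newcommand{\ccL}{\mathbf c_{\mathrm L}}
\newcommand{\dd}{\mathfrak d}
\newcommand{\cS}{\mathcal S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cU}{\mathcal U}
\newcommand{\eps}{\varepsilon}
\newcommand{\ol}{\overline}
\newcommand{\SLE}{\mathrm{SLE}}
\newcommand{\QS}{\mathrm{QS}}
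\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\len}{len}

\title{Reflection positivity quantizes the parameter\\ of Liouville quantum gravity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Ang and Gwynne showed that Liouville quantum gravity ($\gamma$-LQG), coupled to matter so that the total central charge is 26, has a Markov property resembling that of a decorated planar map. We argue in the opposite direction, from the Markov property of planar maps to the central charge.

Suppose that random triangulations weighted by an arbitrary nearest-neighbor spin system converge to $\gamma$-LQG for some $\gamma\in(0,2)$. We prove that $\gamma^2=4m/(m+1)$ for an integer $m\ge2$. If in addition the spin interfaces converge to an independent CLE$_\kappa$ with $\kappa\in[3,4]$, then $\kappa=\gamma^2$, so mismatched limits do not occur. We also prove that the spins cannot converge to an independent Gaussian free field. In particular this applies to the discretized bosonic string in $\R^d$, for every $d\ge1$. The proofs show that positivity of the gluing along a closed geodesic forces a representation of the Virasoro algebra to be unitary.
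\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Overview}

\textbf{Liouville quantum gravity} ($\gamma$-LQG) is a family of random surfaces, each carrying a conformal structure, an area measure $\mu$ and a metric $\dd$. We take $\gamma\in(0,2)$ throughout. The \textbf{Liouville central charge} and the \textbf{matter central charge} are
\begin{equation}\label{eq-c}
\ccL=1+6\Big(\frac2\gamma+\frac\gamma2\Big)^2,\qquad
\cc=26-\ccL=\cc(\gamma^2),\quad\text{where}\quad \cc(\kappa)=1-6\Big(\frac2{\sqrt\kappa}-\frac{\sqrt\kappa}2\Big)^2 .
\end{equation}
A random planar map weighted by a statistical physics model of central charge $\cc$ is expected to converge to $\gamma$-LQG \cite{KPZ}. Where the value of $\gamma$ has been identified rigorously, this has relied on an exact enumeration or a bijection special to the model.

One feature shared by all local models is a Markov property: the two sides of a cycle are independent given the spins on it. Ang and Gwynne \cite{AG} proved a continuum version. If an LQG disk is cut by an SLE$_\kappa$ curve or another local set, then the pieces are conditionally independent given certain information along the cut, provided auxiliary fields bring the total central charge to 26. Their theorem holds for all $\gamma$ and $\kappa$, including \textbf{mismatched} pairs, for which $\cc(\kappa)\ne\cc$.

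In this paper we ask what the discrete Markov property says about the scaling limit. Conditional independence need not survive a limit, since the information conditioned on may disappear. But in a spin system the two sides of a cycle also have the same conditional law, up to a reflection. This gives an inequality, \textbf{reflection positivity}, which does survive. We show that it confines $\gamma$ to the sequence
\[
\sqrt{8/3},\quad\sqrt3,\quad\sqrt{16/5},\quad\sqrt{10/3},\quad\dots
\]
This is a counterpart for random surfaces of the theorem of Friedan, Qiu and Shenker \cite{FQS} on unitary conformal field theories. The spin system need not be solvable, critical or ferromagnetic, and the spins need not have a scaling limit. When the spin interfaces do have a limit, the same inequality can force the total central charge to equal 26.

\subsection{Spin systems on random triangulations}

As in \cite[Appendix A]{AG}, triangulations may have multiple edges but not self-loops.

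\begin{defn}\label{def-spin}
A \textbf{spin system} is a $\sigma$-finite measure space $(S,\sigma)$ with a symmetric measurable function $w:S^3\to[0,\infty)$. A triangulation of the sphere with spins $(s_v)$ on its vertices has weight
\[
\prod_{\text{faces }\{u,v,v'\}}w(s_u,s_v,s_{v'})\prod_v\sigma(ds_v).
\]
Let $Z_n$ be the total weight of edge-rooted triangulations with $2n$ faces. We assume that it is finite, and positive for large $n$, and let $M_n$ be a sample from the normalized weights. We also allow the \textbf{pinned} case, where $\sigma$ is Lebesgue measure on $\R^d$, $w$ is translation invariant, and one spin is fixed at $0$.
\end{defn}

Edge interactions can be absorbed in $w$. Examples include Ising, Potts and $O(N)$ spin models at any temperature, colorings, hard-core models and height models. The pinned model with $w(s_1,s_2,s_3)=\exp(-\frac14\sum_{i<j}|s_i-s_j|^2)$ is the \textbf{discretized bosonic string} in $\R^d$.

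Gluing equilateral triangles makes $M_n$ a Riemann surface. Let $d_\gamma$ be the dimension of $\gamma$-LQG.

\begin{defn}\label{def-conv}
The model \textbf{converges to $\gamma$-LQG} if the following hold.
\begin{enumerate}
\item[(a)] For some $\lambda>0$ the sequence $\lambda^{-n}Z_n$ is regularly varying, of any index.
\item[(b)] There are constants $a_n$, regularly varying of index $1/d_\gamma$, and a coupling of conformal embeddings of the $M_n$ in $\Ch$ with a unit area $\gamma$-LQG sphere $(\Ch,\Phi)$, such that a.s.\ the largest diameter of a face tends to $0$, the normalized area measures converge weakly to $\mu$, and the graph distances divided by $a_n$ converge uniformly to $\dd$.
\end{enumerate}
\end{defn}

We will sometimes also keep track of \textbf{matter} $Y_n$, of one of two kinds. The \textbf{interfaces} are the dual cycles separating the vertices with spin in a fixed set $S_+\subset S$ from the others. A \textbf{spin field} is a fixed real function of the spins, interpolated affinely on faces and viewed modulo additive constant. In the pinned case we only allow spin fields given by linear functions. We say that the matter \textbf{converges to an independent $Y$} if $Y_n\to Y$ a.s.\ in the coupling above and $Y$ is independent of $\Phi$. For interfaces this means that the macroscopic loops converge uniformly, modulo parametrization. For fields it means convergence in some negative Sobolev space.

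\subsection{Main results}

\begin{thm}\label{thm-quant}
If a spin system converges to $\gamma$-LQG with $\gamma\in(0,2)$, then for some integer $m\ge2$,
\begin{equation}\label{eq-list}
\gamma^2=\frac{4m}{m+1},\qquad\text{equivalently}\qquad\cc=1-\frac6{m(m+1)} .
\end{equation}
\end{thm}

So the Brownian sphere ($m=2$) is isolated among the possible limits. Also, no spin system converges to the $\sqrt2$-LQG associated with spanning trees, or to the LQG with $\ccL=30$ conjectured for meanders.

Our second result derives the relation $\ccL+\cc(\kappa)=26$ from the discrete model.

\begin{thm}\label{thm-cle}
Suppose a spin system converges to $\gamma$-LQG with $\gamma\in(0,2)$, and its interfaces converge to an independent nested $\mathrm{CLE}_\kappa$ on the sphere with $\kappa\in[3,4]$. Then $\kappa=\gamma^2$.
\end{thm}

For example, if Ising-weighted triangulations converge to any subcritical LQG sphere with an independent CLE$_3$, then $\gamma=\sqrt3$. Our third result is a form of the ``$\cc=1$ barrier''.

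\begin{thm}\label{thm-gff}
If a spin system converges to $\gamma$-LQG with $\gamma\in(0,2)$, then no spin field converges to a nonzero multiple of an independent Gaussian free field (GFF). In particular, for no $d\ge1$ does the discretized bosonic string in $\R^d$ converge to subcritical LQG with independent free fields as its coordinates.
\end{thm}

These theorems come from a statement about the continuum alone. Let $\QS_2$ be the infinite measure on $\gamma$-LQG spheres with two points $y,z$ sampled from $\mu$. A loop is \textbf{admissible} if it is not contractible in $\Ch\setminus\{y,z\}$ and has $\dd$-distance greater than $1$ from $y$ and from $z$. A \textbf{neck} is an admissible loop of minimal length. A neck exists with positive measure, and it is then unique and simple (Lemma~\ref{lem-neck}).

Let $L\ni y$ and $R\ni z$ be the two sides of the neck. Parametrize it as $\eta:\R/\Z\to\Ch$ at constant speed, from a uniform starting point, with $L$ on its left. Let $G:L\to\D$ be conformal with $G(y)=0$ and $G(\eta(0))=1$, and define
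\begin{equation}\label{eq-side}
\cS_L=\big(G_*(\mu|_L),\ G\circ\eta,\ \min\{\dd(y,G^{-1}(\cdot)),\dd(y,\eta)\}\big).
\end{equation}
Define $\cS_R$ in the same way, using $z$ and an \emph{anticonformal} map. If there is matter, we add $Y\circ G^{-1}$ to the list; for loops this denotes the images under $G$ of the loops in $L$. For $p\in\R$, let $P_p$ be the measure $\mu(\Ch)^p\,\QS_2$ restricted to the existence of a neck.

\begin{defn}\label{def-rp}
The $\gamma$-LQG sphere, with or without matter, is \textbf{reflection positive} if for some $p$,
\begin{equation}\label{eq-rp}
\int F(\cS_L)F(\cS_R)\,dP_p\ge0
\end{equation}
for each bounded measurable real $F$ which vanishes unless the area of the side lies in some compact subset of $(0,\infty)$.
\end{defn}

\begin{thm}\label{thm-cont}
If the $\gamma$-LQG sphere is reflection positive, then \eqref{eq-list} holds for some integer $m\ge2$.
\end{thm}

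Thus for all other $\gamma$, no auxiliary information can make the two sides of the neck conditionally independent \emph{and identically distributed}. This does not conflict with \cite{AG}. An imaginary geometry field of central charge less than 1 changes sign under reflection, so it gives the two sides different conditional laws.

\begin{remark}
Convergence is a hypothesis in Theorems~\ref{thm-quant}--\ref{thm-gff}, and we do not prove it for any model. We also do not treat $\gamma=2$, or prove that each value in \eqref{eq-list} occurs. The latter is expected from the ADE height models \cite{Kos}. For recent convergence results under uniformization, for other classes of maps, see \cite{HY,OAI}.
\end{remark}

\subsection{Earlier work}

Reflection positivity through the sites of a fixed lattice is classical \cite{FILS}. In physics, \eqref{eq-list} is obtained by assuming that the matter is a unitary conformal field theory and combining \cite{FQS} with the relation $\ccL+\cc=26$. We use the algebraic theorem of \cite{FQS} but neither of these assumptions. The subtraction of central charges behind Theorem~\ref{thm-cle} follows the idea of the coset construction \cite{GKO}. Other rigorous work on the $\cc=1$ barrier includes \cite{BGS}, and the discrete Markov property itself is studied in \cite{AFS}.

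Our main probabilistic input is the conformal welding theorem of Ang, Holden and Sun \cite{AHS}. The Loewner energy is known to govern how the SLE loop measure and its welding respond to smooth deformations \cite{CW,BJ}; see also \cite{FS}. The link between Grunsky determinants and Virasoro modules used in Appendix~\ref{sec-vir} goes back to Kirillov and Yuriev \cite{KY}; see also \cite{BB}. Our estimates for geodesics use a comparison of distances around and across annuli which Miller and Qian \cite{MQ} introduced to prove removability.

\subsection{Main ideas of the proof}

\noindent\textbf{Step 1.} A separating cycle is the shortest one if and only if it is the shortest on each of its two sides. So a spin system is reflection positive across its neck, with no reweighting of the map. The neck is determined by the metric, so the inequality passes to the limit (Section~\ref{sec-limit}).

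\medskip\noindent\textbf{Step 2.} On each side of the neck we cut a hole along an SLE$_{\gamma^2}$ loop. Given the annulus between the holes, their fillings are independent LQG disks, weighted by the exponential of $\cc/2$ times a mass of Brownian loops (Section~\ref{sec-holes}).

\medskip\noindent\textbf{Step 3.} Changing a filling changes the conformal parametrization of the neck by an analytic diffeomorphism. We build test functions which force each side to be close to a prescribed analytic deformation of one fixed surface. Then the neck is close to an analytic curve $\Gamma$, and the weight is close to a multiple of $\exp(-\frac{\cc}{24}I^L(\Gamma))$, where $I^L$ is the Loewner energy. The difficulty is to control a rough conformal welding by separate conditions on its two sides. We do this with Dirichlet energies (Sections~\ref{sec-ext}--\ref{sec-final}).

\medskip\noindent\textbf{Step 4.} It follows that $\exp(-\frac{\cc}{24}I^L)$ is a positive definite kernel. Its Taylor coefficients are inner products in the Virasoro vacuum module, so \cite{FQS} applies (Appendix~\ref{sec-vir}).

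\section{Preliminaries}

\subsection{LQG surfaces and the LQG metric}

We use the LQG sphere and disk of \cite{DMS}, and the following facts.

\begin{enumerate}
\item[(L1)] If the unmarked LQG sphere is embedded using Haar measure on the M\"obius group, its field is the Liouville field, up to a constant factor in the measure \cite[Theorem 1.2]{AHS2}. This is a GFF plus a fixed function plus a constant whose law is equivalent to Lebesgue measure. Marked points sampled from $\mu$ add $\gamma$-log singularities. So for statements about $\QS_2$-null sets we may take $(y,z)=(0,\infty)$ and $\Phi$ a GFF plus a continuous function on $\C\setminus\{0\}$. Its law is then quasi-invariant under adding constants and elements of $C_c^\infty(\C\setminus\{0\})$.

\item[(L2)] Let $\pi_\ell$ be the probability law of the LQG disk with boundary length $\ell$ and a uniform boundary point. Its boundary length measure is a measurable function of its area measure, because the area measure determines the field \cite{BSS}. Given the boundary length measure, the area is less than any given $\eps>0$ with positive probability. Indeed, given its harmonic part the field is a zero boundary GFF plus that part (see \cite[Section 2.3]{AG}), and we may subtract a large bump function.

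\item[(L3)] The metric $\dd$ is a length metric. It is local and conformally covariant, and adding a continuous function $\varphi$ to $\Phi$ multiplies the length element by $e^{\gamma\varphi/d_\gamma}$ \cite{GM}. There are deterministic $\chi,\chi'>0$ such that for each $\eps>0$ and each compact set avoiding $y,z$, there is a.s.\ a constant $C$ with
\begin{gather}
C^{-1}|x-x'|^{\chi'}\le\dd(x,x')\le C|x-x'|^{\chi},\label{eq-holder}\\
\dd(\text{around }B_{2\rho}(x)\setminus B_\rho(x))\le C\rho^{-\eps}\,\dd(\text{across }B_{2\rho}(x)\setminus B_\rho(x)).\label{eq-around}
\end{gather}
Here $x,x'$ lie in the compact set, and in \eqref{eq-around} $\rho$ is small and dyadic and $x\in\frac\rho{20}\Z^2$. The first bound is \cite[Theorem 1.7]{DFGPS}. The second follows from the superpolynomial concentration in \cite[Proposition 3.1]{DFGPS} and the Borel--Cantelli lemma.
\end{enumerate}

We also use Rad\'o's theorem \cite[Theorem 2.11]{Pom}: if parametrized Jordan curves converge uniformly to a Jordan curve, then their normalized Riemann maps converge uniformly on $\ol\D$.

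\subsection{SLE loops}

For disjoint nonpolar closed sets $V_1,V_2\subset\Ch$, let $\Lambda^*(V_1,V_2)$ be the renormalized mass of Brownian loops hitting both \cite{FL}. It is finite and M\"obius invariant. The subtracted divergence does not depend on the sets, so enlarging them increases $\Lambda^*$ by the ordinary mass of the additional loops.

\begin{enumerate}
\item[(S1)] For $\kappa\le4$ there is a M\"obius and reflection invariant measure $\SLE$ on Jordan curves such that the measures
\begin{equation}\label{eq-restr}
\SLE_U(d\xi)=1_{\xi\subset U}\exp\Big(\frac{\cc(\kappa)}2\Lambda^*(\xi,U^c)\Big)\SLE(d\xi)
\end{equation}
are conformally invariant \cite{Zhan}. The loops winding around a given compact annulus inside it have finite, positive mass. Except in (S3) and the proof of Theorem~\ref{thm-cle}, we take $\kappa=\gamma^2$.

\item[(S2)] Decorate an LQG sphere by an independent loop from $\SLE$. Given one side, with boundary length $\ell$, the other side is a sample from $\pi_\ell$, conformally welded to it by boundary length starting from a uniform point \cite[Theorem 1.1]{AHS}. The welding is unique.

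\item[(S3)] For $\kappa\in(8/3,4]$, nested CLE$_\kappa$ on $\Ch$ is M\"obius and reflection invariant, and its intensity measure is a multiple of $\SLE$. Given a loop chosen from the counting measure, the loops on either side form a nested CLE$_\kappa$ in that side \cite{KW,ACSW}. The number of loops winding around a fixed compact annulus inside it has a geometric tail.
\end{enumerate}

\subsection{The Loewner energy kernel}\label{sec-kernel}

Let $\mathbb S=\partial\D$, $\D^*=\Ch\setminus\ol\D$ and $\iota(x)=1/\bar x$. We need two formulas for the Loewner energy $I^L$ of an analytic Jordan curve. First, let $h$ be conformal near the closure of an annulus $A$ whose boundary components are separated by $\mathbb S$. Then \cite{Wang2,CW}
\begin{equation}\label{eq-E1}
I^L(h(\mathbb S))=12\Lambda^*(\mathbb S,A^c)-12\Lambda^*(h(\mathbb S),h(A)^c).
\end{equation}
Second, let $f(x)=x+O(1)$ be conformal near $\ol{\D^*}$. Its \textbf{Grunsky matrix} is $Z_f=(\sqrt{nm}\,b_{nm})_{n,m\ge1}$, where $\log\frac{f(x)-f(x')}{x-x'}=-\sum b_{nm}x^{-n}x'^{-m}$. Then \cite{TT,Wang}
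\begin{equation}\label{eq-E2}
I^L(f(\mathbb S))=-12\log\det(1-Z_f^*Z_f).
\end{equation}

For $r\in(0,1)$, let $\cU_r$ be the set of Laurent polynomials $f(x)=x+\sum_{n\ge1}b_nx^{-n}$ which are injective on $\{|x|>r\}$. For $f\in\cU_r$, let $\psi_f$ be $f$ followed by a conformal map from the inside of $f(\mathbb S)$ onto $\D$, with $\psi_{\mathrm{id}}=\mathrm{id}$. Thus $\psi_f$ is an analytic diffeomorphism of $\mathbb S$ which extends conformally to $\{r<|x|\le1\}$.

For $f,f'\in\cU_r$, conformal welding gives an analytic curve $\Gamma_{ff'}$, and conformal maps $\alpha_{ff'}$ on $\D$ and $\beta_{ff'}$ on $\D^*$ onto its two sides, with
\[
\alpha_{ff'}\circ\psi_f=\beta_{ff'}\circ\psi_{f'}\text{ on }\mathbb S,\qquad\beta_{ff'}(x)=x+o(1)\text{ at }\infty .
\]

\begin{prop}\label{prop-vir}
Let $c<1$ and $r\in(0,1)$. If $\exp(-\frac c{24}I^L(\Gamma_{ff'}))$ is a positive semidefinite kernel on $\cU_r$, then $c=1-\frac6{m(m+1)}$ for some integer $m\ge2$.
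\end{prop}

This is proved in Appendix~\ref{sec-vir}, together with the formula
\begin{equation}\label{eq-kernel}
\exp\Big(\frac1{12}I^L(\Gamma_{ff'})\Big)=\frac{|\det(1-Z_{f'}^*Z_f)|^2}{\det(1-Z_f^*Z_f)\det(1-Z_{f'}^*Z_{f'})} .
\end{equation}

\subsection{Necks}

Let $\mathcal B_y,\mathcal B_z$ be the closed $\dd$-balls of radius 1 about $y$ and $z$. A loop is \textbf{weakly admissible} if it is admissible with ``greater than 1'' replaced by ``at least 1''. We use $|s-s'|$ for the distance on $\R/\Z$.

\begin{lemma}\label{lem-neck}
The following hold $\QS_2$-a.e.
\begin{enumerate}
\item[(i)] Admissible and weakly admissible loops have the same infimal length.
\item[(ii)] A neck $\eta$ is simple, and it is the only weakly admissible loop of minimal length. Each path $\omega$ from $\eta(s)$ to $\eta(s')$ avoiding $\mathcal B_y\cup\mathcal B_z$ satisfies $|s-s'|\le\len(\omega)/\len(\eta)$.
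\item[(iii)] A neck has zero Lebesgue measure and zero $\mu$-measure.
\end{enumerate}
Moreover, with positive measure there is a neck and $\mathcal B_y$ separates some nonempty open subset of $L\setminus\mathcal B_y$ from it.
\end{lemma}

\begin{proof}
(i) Replace the radius 1 by $r$. The infimal length is monotone in $r$, so it has countably many discontinuities. By Fubini's theorem and the scaling of $\QS_2$, it is a.e.\ continuous at $r=1$.

(ii) A non-simple admissible loop has a shorter admissible subloop. Given $\omega$, one of the two loops formed by $\omega$ and an arc of $\eta$ is admissible, so the other arc is no longer than $\omega$.

If there is a second minimizer, then some rational disk $U$, at positive distance from $\mathcal B_y\cup\mathcal B_z$, meets $\eta$ and misses the second minimizer. Let $\varphi\ge0$ be smooth with $\{\varphi>0\}=U$. If this event occurs for $\Phi+t\varphi$, then for every $t'>t$ the balls are unchanged and all minimizers for $\Phi+t'\varphi$ miss $U$. So the event occurs for at most one $t$, and it is null by (L1) and Fubini's theorem.

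(iii) Consider a fixed point, or a point sampled from $\mu$. By scale invariance and tail triviality of the GFF, it is a.s.\ surrounded by arbitrarily small pairs of nested annuli such that the distance around the outer one is less than the distance across the inner one. By (ii), a neck cannot visit such a point.

For the last claim, take $(y,z)=(0,\infty)$ and modify an arbitrary sample. First add a constant so that $\mathcal B_y\subset\{|x|<1/2\}$ and $\mathcal B_z\subset\{|x|>2\}$. Next take a short loop near $y$, not surrounding $y$, and add a large bump function inside it. Then the loop stays in $\mathcal B_y$ and surrounds points outside $\mathcal B_y$. Finally subtract $T\varphi$, where $\varphi\ge0$ is supported in $\{0.8<|x|<1.2\}$ and equals 1 near $\mathbb S$. As $T\to\infty$ the infimal length tends to 0, while admissible loops leaving $\{0.7\le|x|\le1.3\}$ have length bounded below. So for large $T$ the infimum is attained. The added function can be chosen from a countable family, so (L1) gives the claim.
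\end{proof}

\section{Proofs of main theorems}

In Section~\ref{sec-limit} we show that limits of spin systems are reflection positive. In Section~\ref{sec-key} we state our key estimate, Proposition~\ref{prop-key}, whose proof is deferred to Section~\ref{sec-proof}. In Section~\ref{sec-deduce} we deduce the theorems.

\subsection{Reflection positivity of scaling limits}\label{sec-limit}

We give the entries of \eqref{eq-side} the weak and uniform topologies. For matter we use convergence on compact subsets of $\D$. The resulting space is separable and metrizable.

\begin{prop}\label{prop-limit}
If a spin system converges to $\gamma$-LQG, then the $\gamma$-LQG sphere is reflection positive. If the matter converges to an independent $Y$, which is a nested CLE or a multiple of the GFF, then the same holds with matter $Y$.
\end{prop}

\begin{proof}
\emph{The discrete inequality.} Fix $N$. Divide graph distances by $a_N$ and give each face area $1/(2N)$. Consider triangulations of all sizes, with the weights of Definition~\ref{def-spin} multiplied by $\lambda^{-1/2}$ per face and divided by the number of automorphisms. Integrate two marked points $y,z$ against area. Distances from a marked point are measured from the vertices of its face.

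Give the edges independent uniform labels in $[0,1]$. The \emph{cost} of a set of edges is the pair consisting of its cardinality and the sum of its labels, and costs are ordered lexicographically. Call a simple cycle admissible if it separates $y$ from $z$ and has distance greater than 1 from both. Let $\eta^N$ be the cheapest admissible cycle, if there is one, started at a uniform vertex. Define $\cS^N_L,\cS^N_R$ by \eqref{eq-side}, interpolating distances affinely.

We claim that an admissible cycle with sides $L,R$ is the cheapest if there is no cheaper one in $\ol L$ and none in $\ol R$. Let $L'$ be the side containing $y$ of another admissible cycle. Viewing sides as sets of faces,
\[
\operatorname{cost}\partial(L\cap L')+\operatorname{cost}\partial(L\cup L')\le\operatorname{cost}\partial L+\operatorname{cost}\partial L' .
\]
The two boundaries on the left separate $y$ from $z$ and use only edges of $\partial L\cup\partial L'$. So they contain admissible cycles, in $\ol L$ and $\ol R$ respectively. Hence the left side is at least $2\operatorname{cost}\partial L$, which proves the claim.

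A shortest path from $y$ to the cycle stays in $\ol L$. So the condition that the cycle is $\eta^N$ is the product of a condition on $L$ and the same condition on the mirror image of $R$. The weights factor in the same way because $w$ is symmetric. Gluing two loopless triangulated disks with simple boundaries of equal length gives a loopless triangulation. So for $F$ as in Definition~\ref{def-rp},
\begin{equation}\label{eq-discrete}
\int F(\cS^N_L)F(\cS^N_R)=\sum_{k\ge2}\frac1k\int I_k(b)^2\,db\ge0 .
\end{equation}
Here $b$ ranges over the spins and labels on a rooted cycle of length $k$, with the root spin fixed in the pinned case. The quantity $I_k(b)$ is the integral of $F$ over marked disks with boundary data $b$ which satisfy the one-sided condition.

\emph{The limit.} Suppose also that $F$ is continuous, and vanishes unless the marked point has distance at least $1+\delta$ from the boundary, for some $\delta>0$. The total mass of marked triangulations with $2n$ faces is proportional to $n\lambda^{-n}Z_n$. By regular variation, after normalization the law of the area $n/N$ converges on compact subsets of $(0,\infty)$ to a power law. Also $a_n/a_N\to t^{1/d_\gamma}$ when $n/N\to t$, which is how $\dd$ scales with area. The law of the area under $\QS_2$ is a power law too. So the marked surfaces converge to a multiple of $\mu(\Ch)^p\,\QS_2$ for some $p$.

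By bounded convergence, it remains to show that in the coupling of Definition~\ref{def-conv}, with converging marked points and starting points, $F(\cS_L^N)F(\cS_R^N)$ tends to $F(\cS_L)F(\cS_R)$ if there is a neck and to 0 otherwise. If the limit has no admissible loop then the product is eventually 0. Otherwise, each admissible loop is approximated by admissible cycles of asymptotically no greater length. So by Lemma~\ref{lem-neck}(i) and Arzel\`a--Ascoli, the $\eta^N$ have subsequential uniform limits, and these are weakly admissible loops of minimal length.

If there is no neck, each limit has distance exactly 1 from $\{y,z\}$, so the product is eventually 0. If there is a neck, then $\eta^N\to\eta$ by Lemma~\ref{lem-neck}(ii). Rad\'o's theorem and Lemma~\ref{lem-neck}(iii) then give $(\cS^N_L,\cS_R^N)\to(\cS_L,\cS_R)$.

This proves \eqref{eq-rp} for such $F$. It extends to measurable $F$ by approximation, since $P_p$ is finite when the total area is restricted to a compact subset of $(0,\infty)$.
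\end{proof}

\subsection{Positivity of the Loewner energy kernel}\label{sec-key}

An \textbf{observable} is a bounded continuous real function of matter on $\D$.

\begin{prop}\label{prop-key}
Suppose the $\gamma$-LQG sphere is reflection positive, with or without independent M\"obius invariant matter $Y$. There is $r\in(0,1)$ such that for all $f_1,\dots,f_k\in\cU_r$ and all observables $O_1,\dots,O_k$, the matrix
\begin{equation}\label{eq-key}
\exp\Big(-\frac{\cc}{24}I^L(\Gamma_{ij})\Big)\,\E\big[O_i(Y\circ\alpha_{ij})\,O_j(Y\circ\beta_{ij}\circ\iota)\big]
\end{equation}
is positive semidefinite. Here the subscript $ij$ stands for $f_if_j$, and without matter the expectation is omitted.
\end{prop}

By truncation, this extends to the unbounded continuous observables used below, which are square integrable.

\subsection{Proofs of Theorems~\ref{thm-quant}--\ref{thm-gff} and~\ref{thm-cont}}\label{sec-deduce}

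\begin{proof}[Proof of Theorems~\ref{thm-cont} and~\ref{thm-quant}]
Theorem~\ref{thm-cont} follows from Propositions~\ref{prop-key} and~\ref{prop-vir}. Adding Proposition~\ref{prop-limit} gives Theorem~\ref{thm-quant}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-gff}]
Suppose not, and normalize $Y$ to have covariance $-\log|x-x'|$. By Propositions~\ref{prop-limit} and~\ref{prop-key}, \eqref{eq-key} defines a positive semidefinite form on formal linear combinations of pairs $(f,O)$.

For small real $b$ let $f_b(x)=x+b/x$. Since $\frac{f_b(x)-f_b(x')}{x-x'}=1-\frac b{xx'}$, we have $Z_{f_b}=\operatorname{diag}(b^n)$. Let $v_b=b^{-1}((f_b,1)-(\mathrm{id},1))$. By \eqref{eq-kernel},
\[
\langle v_b,v_b\rangle=\frac2{b^2}\Big(1-\prod_{n\ge1}(1-b^{2n})^{\cc/2}\Big)\longrightarrow\cc\qquad\text{as }b\to0 .
\]
Let $X_1,X_2$ be the integrals of a field on $\D$ against $\varphi(|x|)\cos(\arg x)$ and $\varphi(|x|)\sin(\arg x)$. Here $\varphi\in C_c^\infty(0,1)$ is normalized so that the first test function integrates $x$ to 1. Let $v=(\mathrm{id},X_1^2-X_2^2)$.

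Expanding the logarithm shows that $X_a(Y)$ and $X_{a'}(Y\circ\iota)$ have covariance $1_{a=a'}$. So $\langle v,v\rangle=4$ by Wick's formula. For the pair $(f_b,\mathrm{id})$ we have $\beta=f_b$. The covariance of $Y\circ f_b$ exceeds that of $Y$ by $\operatorname{Re}\sum_n\frac1n(\frac b{xx'})^n$. This raises the variance of $X_1$ by $b$ and lowers that of $X_2$ by $b$, so $\langle v_b,v\rangle\to2$. The Cauchy--Schwarz inequality gives $4\le4\cc$, contradicting $\cc<1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-cle}]
Let $c'=\cc(\kappa)\in[\frac12,1]$. We will choose observables for which the expectation in \eqref{eq-key} is a positive multiple of $\exp(\frac{c'}{24}I^L(\Gamma_{ij}))$. Proposition~\ref{prop-vir} then gives $\cc-c'\in\{0,\frac12,\frac7{10},\dots\}$. Since $\cc-c'<\frac12$, this forces $\cc=c'$, that is, $\kappa=\gamma^2$.

Set $f_0=\mathrm{id}$ and $\psi_i=\psi_{f_i}$. Fix $r'\in(r,1)$ and let $A=\{r'<|x|<1/r'\}$. Let $h_{ij}$ be the conformal map on $A$ given by $\alpha_{ij}\circ\psi_i$ inside $\mathbb S$ and by $\beta_{ij}\circ\iota\circ\psi_j\circ\iota$ outside. Let $K_1^{ij},K_2^{ij}$ be the inner and outer components of $h_{ij}(A)^c$, and let $T_{ij}=\Lambda^*(\Gamma_{ij},h_{ij}(A)^c)$.

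For a loop $\xi$ winding around $A\cap\D$, let $m_i(\xi)$ be the mass of Brownian loops in $\D$ hitting both $\psi_i(\xi)$ and $\psi_i(r'\mathbb S)$. A Brownian loop hitting $K_1^{ij}$ and $\Gamma_{ij}$ must hit $h_{ij}(\xi)$, so
\begin{equation}\label{eq-m}
\Lambda^*(h_{ij}(\xi),K_1^{ij})=\Lambda^*(\Gamma_{ij},K_1^{ij})+m_i(\xi).
\end{equation}

Let $\nu$ be the intensity measure of pairs of CLE loops. We compute its pullback by $h_{ij}$, on pairs $(\xi,\iota\xi')$ with $\xi,\xi'$ winding around $A\cap\D$. The map $h_{i0}$ extends conformally to $\{|x|>r'\}\cup\{\infty\}$, which contains the whole side of $\xi$ in which $\iota\xi'$ lies. By (S3) and \eqref{eq-restr}, the pullback of $\nu$ by $h_{i0}$ has density
\[
\exp\Big(-\frac{c'}2\big[\Lambda^*(h_{i0}(\xi),K_1^{i0})-\Lambda^*(\xi,K_1^{00})\big]\Big)
=\exp\Big(-\frac{c'}2\big[T_{i0}-T_{00}+(m_i-m_0)(\xi)\big]\Big).
\]
The equality uses \eqref{eq-m} and the fact that $T_{i0}-\Lambda^*(\Gamma_{i0},K_1^{i0})$ does not depend on $i$. Indeed, this difference is a conformally invariant mass of loops avoiding $K_1^{i0}$. Apply the same argument to $h_{ij}\circ h_{i0}^{-1}$, which extends conformally across the inner component. By \eqref{eq-E1}, the pullback of $\nu$ by $h_{ij}$ has density
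\[
\exp\Big(\frac{c'}{24}I^L(\Gamma_{ij})\Big)\,e^{-\frac{c'}2(m_i-m_0)(\xi)}\,e^{-\frac{c'}2(m_j-m_0)(\xi')} .
\]

Fix a compact round annulus in $A\cap\D$. Let $\varphi\ge0$ be a bounded continuous function of loops which is positive exactly on the loops winding around its interior. Let $O_i$ be the sum of $\varphi(\xi)e^{\frac{c'}2(m_i-m_0)(\xi)}$ over all $\xi$ such that $\psi_i(\xi)$ is a loop of the configuration. The expectation in \eqref{eq-key} is then $\exp(\frac{c'}{24}I^L(\Gamma_{ij}))\,\E[O_0(Y)O_0(Y\circ\iota)]$. The last factor is finite by (S3). It is at least $\E[O_0(Y)]^2>0$, by \eqref{eq-key} for the pairs $(\mathrm{id},O_0)$ and $(\mathrm{id},1)$.
\end{proof}

\section{From reflection positivity to the Loewner energy}\label{sec-proof}

The goal of this section is to prove Proposition~\ref{prop-key}. Fix $p$ as in Definition~\ref{def-rp} and write $P=P_p$.

\subsection{Cutting a hole on each side}\label{sec-holes}

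Given a sample from $P$, sample loops $\xi_1$ from $\SLE_L$ and $\xi_2$ from $\SLE_R$. They bound closed Jordan domains $K_1\subset L$ and $K_2\subset R$, the \textbf{holes}. Let $H_L$ be the event that $K_1$ is disjoint from $\mathcal B_y$ and is separated from $\eta$ by $\mathcal B_y$. Define $H_R$ similarly. The event $H_L$ has positive measure by Lemma~\ref{lem-neck}.

Mark a point on each of $\xi_1,\xi_2$ uniformly from LQG length. Let $\cD_1,\cD_2$ be the LQG surfaces in the holes and let $\ell_1,\ell_2$ be their boundary lengths. Let $\cA$ be the LQG surface between the holes, with all its marked points.

\begin{lemma}\label{lem-holes}
There is a measure $\mathfrak m$ such that on $H_L\cap H_R$ the law of $(\cA,\cD_1,\cD_2)$ is
\[
\mu(\Ch)^p\,W\,\mathfrak m(d\cA)\,\pi_{\ell_1}(d\cD_1)\,\pi_{\ell_2}(d\cD_2),
\]
where
\begin{equation}\label{eq-W}
W=\exp\Big(\frac{\cc}2\big[\Lambda^*(K_1,\ol R)+\Lambda^*(K_2,\ol L)-\Lambda^*(K_1,K_2)\big]\Big).
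\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq-restr}, on pairs of loops bounding disjoint holes,
\[
e^{\frac{\cc}2\Lambda^*(K_1,K_2)}\SLE(d\xi_1)\SLE(d\xi_2)=\SLE(d\xi_1)\SLE_{K_1^c}(d\xi_2)=\SLE(d\xi_2)\SLE_{K_2^c}(d\xi_1).
\]
Decorate $\QS_2$ by this measure, and restrict to $y,z$ lying between the holes. In the middle expression, $\xi_2$, $y$ and $z$ are sampled from measures intrinsic to the surface outside $K_1$. So by (S2), the conditional law of $\cD_1$ given $(\cA,\cD_2)$ is $\pi_{\ell_1}$. The same holds with the indices exchanged. Hence the conditional law of $(\cD_1,\cD_2)$ given $\cA$ is $\pi_{\ell_1}\times\pi_{\ell_2}$.

All admissible loops lie in the component of $\Ch\setminus(\mathcal B_y\cup\mathcal B_z)$ adjacent to both balls. On $H_L\cap H_R$, this component and the two balls avoid the holes. By locality of $\dd$, the event that there is a neck and $H_L\cap H_R$ holds is therefore determined by $\cA$, and on this event so is the neck. Restricting to it does not change the conditional law. By \eqref{eq-restr}, the law in the statement has density $\mu(\Ch)^pW$ with respect to this restricted measure.
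\end{proof}

The same argument with one hole shows that on $H_L$, the conditional law of $\cD_1$ given the surface outside $K_1$ is equivalent to $\pi_{\ell_1}$.

Let $\cA_L$ denote the annulus $L\setminus K_1$, viewed modulo conformal maps, together with its total area, the parametrization of $\eta$, and the length measure and marked point on $\xi_1$. It is determined by $\cA$. Welding a disk $\cD$ to $\cA_L$ gives a conformal disk $\cA_L\cup\cD$ with parametrized boundary $\eta$. Define $\cA_R$ similarly, with the opposite orientation. Recall that $\pi_\ell$ is invariant under reversal of orientation.

\subsection{Functions on the neck have finite energy}\label{sec-ext}

Let $a=1/(2\chi')$. For $u:\R/\Z\to\C$, let $\|u\|_*$ be the sum of its supremum norm, its total variation and its $a$-H\"older seminorm. If $G:L\to\D$ is conformal then $\|G\circ\eta\|_*<\infty$. Indeed, $\eta$ is $1/\chi'$-H\"older by \eqref{eq-holder}, and by the Beurling estimate a boundary arc of diameter $\rho$ has harmonic measure $O(\rho^{1/2})$.

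\begin{lemma}\label{lem-ext}
For $P$-a.e.\ surface there is a constant $C_\eta$ such that each $u$ with $\|u\|_*<\infty$ has the form $U\circ\eta$, where $U\in W^{1,2}(\Ch)$ is continuous and
\[
\int|\nabla U|^2\le C_\eta\|u\|_*^{3/2}\|u\|_\infty^{1/2}.
\]
Any continuous function which agrees with $U$ on $\eta$ and has finite energy on $L$ and on $R$ also belongs to $W^{1,2}(\Ch)$.
\end{lemma}

\begin{proof}
Take $(y,z)=(0,\infty)$ and fix $\eps<a\chi/4$. Let $\rho$ be small and dyadic. For $x\in\frac\rho{20}\Z^2$ with $B_\rho(x)\cap\eta\ne\emptyset$, let $J_x$ be the shortest closed arc of $\R/\Z$ containing $\eta^{-1}(B_\rho(x))$. Lemma~\ref{lem-neck}(ii) and \eqref{eq-holder} give $|J_x|\le C\rho^\chi$. We first show that
\begin{equation}\label{eq-mult}
\text{each }s\in\R/\Z\text{ lies in at most }C\rho^{-2\eps}\text{ of the arcs }J_x .
\end{equation}

Let $\omega$ be a nearly shortest loop around $B_{2\rho}(x)\setminus B_\rho(x)$. Each visit of $\eta$ to $B_\rho(x)$ lies in an excursion inside $\omega$. By Lemma~\ref{lem-neck}(ii), the durations of these excursions and the distances between their endpoints are at most $C\len(\omega)$. So $|J_x|\le C\len(\omega)$. After the end of $J_x$, the curve must cross the annulus in order to leave $B_{2\rho}(x)$. By \eqref{eq-holder} and \eqref{eq-around}, this takes time at least $C^{-1}\rho^\eps v_x$, where $v_x=\max(|J_x|,\rho^{\chi'})$.

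Fix $s$ and a dyadic $v$. If $s\in J_x$ and $v_x\in(v/2,v]$, then during $[s,s+2v]$ the curve spends time at least $C^{-1}\rho^\eps v$ in $B_{2\rho}(x)$. These balls have bounded overlap, so there are at most $C\rho^{-\eps}$ such $x$. Summing over the $O(\log\rho^{-1})$ values of $v$ gives \eqref{eq-mult}.

Assign to each point of $\frac\rho{20}\Z^2$ the value of $u$ at a nearest point of $\eta$, and let $u_\rho$ be the bilinear interpolation. Let $\zeta_\rho=(1-20\rho^{-1}\operatorname{dist}(\cdot,\eta))_+$. For a small dyadic $\rho_0$, set
\[
U=\zeta_{\rho_0}u_{\rho_0}+\sum_{\text{dyadic }\rho<\rho_0}\zeta_\rho\,(u_\rho-u_{2\rho}).
\]
The first term has energy at most $C\|u\|_\infty^2$. On a grid square with corner $x$ which meets the support of $\zeta_\rho$, both $u_\rho$ and $u_{2\rho}$ interpolate values taken by $u$ on $J_x$. So by \eqref{eq-mult}, the term indexed by $\rho$ has energy at most
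\[
C\sum_x\osc(u;J_x)^2\le C\rho^{-2\eps}\|u\|_*\min\big(\|u\|_\infty,\rho^{a\chi}\|u\|_*\big)\le C\rho^{a\chi/2-2\eps}\|u\|_*^{3/2}\|u\|_\infty^{1/2}.
\]
Its supremum is $O(\rho^{a\chi})$. So the series converges uniformly and in $W^{1,2}$, and on $\eta$ it telescopes to $u$.

For the last claim, let $V$ be the real or imaginary part of the difference between the given function and $U$. Then $\operatorname{sgn}(V)(|V|-\delta)_+$ vanishes near $\eta$, has energy bounded uniformly in $\delta$, and tends to $V$ as $\delta\to0$. So $V\in W^{1,2}(\Ch)$.
\end{proof}

\subsection{Prescribing the conformal structure of one side}\label{sec-support}

We first show that refilling a hole can approximate any re-embedding of its complement.

\begin{lemma}\label{lem-support}
Decorate an LQG sphere by an independent loop from $\SLE$, and let $\Omega$ be one side, with boundary length $\ell$. The following holds a.e. Let $h$ be a conformal embedding of a neighborhood of $\ol\Omega$ in $\Ch$, and let $\eps,\delta>0$. With positive $\pi_\ell$-probability, $\cD$ has area less than $\eps$ and the welding of $\cD$ to $\Omega$ has an embedding in $\Ch$ which is within $\delta$ of $h$ on $\ol\Omega$.
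\end{lemma}

\begin{proof}
The welding depends only on boundary length measures, so by (L2) we may ignore the condition on the area. Choose measurably a parametrization of each disk-shaped LQG surface $\cS$ by $\ol\D$. Weld a sample from $\pi_\ell$ to $\cS$, embed the result using Haar measure, and restrict the embedding to $\cS$. Let $\Sigma(\cS)\subset C(\ol\D,\Ch)$ be the closed support of the law of this map.

Embed the loop-decorated sphere using Haar measure. Let $\cS$ be the surface in $\Omega$ and let $e:\ol\D\to\ol\Omega$ be its embedding. Both are functions of $(\Omega,\Phi|_\Omega)$. By (S2), a.e.\ $e\in\Sigma(\cS)$.

Fix a Jordan domain $V$ and a conformal embedding $h$ of a neighborhood of $\ol V$. On the event $\{\ol\Omega\subset V\}$, apply the LQG coordinate change by $h$ to $(\Omega,\Phi|_\Omega)$. This fixes $\cS$ and replaces $e$ by $h\circ e$. The resulting law is absolutely continuous with respect to the original law. For the loop this follows from (S1), and for the field from (L1) and local absolute continuity of the GFF. So a.e.\ on this event, $h\circ e\in\Sigma(\cS)$.

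This holds simultaneously for a countable dense family of domains $V$ and of rational functions $h$ injective near $\ol V$. Since $\Sigma(\cS)$ is closed, Runge's theorem extends it to all $h$.
\end{proof}

We next fix a reference surface. On $H_L$, choose measurably a conformal map $G:L\to\D$ taking an interior point of $K_1$ to 0. Consider the triple
\begin{equation}\label{eq-triple}
\big(G\circ\eta,\ G(\xi_1),\ \mu(L\setminus K_1)\big),
\end{equation}
where the first entry has the uniform topology and the second the uniform topology modulo parametrization. Choose $M$ such that $H_L\cap\{C_\eta\le M,\ \|G\circ\eta\|_*\le M\}$ has positive measure. Let $(g_0,\xi_0,t_0)$ be a value of \eqref{eq-triple} on this event which lies in the support of its law there. Choose $r$ such that $\{|x|\le r\}$ lies inside $\xi_0$. This is the $r$ of Proposition~\ref{prop-key}.

Now fix $f_1,\dots,f_k\in\cU_r$ and write $\psi_i=\psi_{f_i}$. For small $\eps>0$, let $N_i^\eps$ be the set of pairs $(\cA_L,\cD)$ such that $\cD$ has area less than $\eps$ and some conformal map $G':\cA_L\cup\cD\to\D$ satisfies the following.
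\begin{enumerate}
\item[(N1)] The loop $G'(\xi_1)$ is within $\eps$ of $\psi_i(\xi_0)$.
\item[(N2)] The function $u=\psi_i\circ g_0-G'\circ\eta$ has $\|u\|_\infty<\eps$, and its harmonic extension to $\cA_L\cup\cD$ has Dirichlet energy less than $\eps$.
\end{enumerate}
Let $q_i(\cA_L)$ be the $\pi_{\ell_1}$-probability that $(\cA_L,\cD)\in N_i^\eps$.

\begin{lemma}\label{lem-positive}
For each $\eps>0$, with positive measure $H_L$ holds, the area of $\cA_L$ is within $\eps$ of $t_0$, and $q_i(\cA_L)>0$ for all $i$.
\end{lemma}

\begin{proof}
Let $\delta$ be much smaller than $\eps$. With positive measure, $H_L$ holds, $C_\eta\le M$, $\|G\circ\eta\|_*\le M$, and \eqref{eq-triple} is within $\delta$ of $(g_0,\xi_0,t_0)$. Fix such a sample and an index $i$.

Glue $\Ch\setminus G^{-1}(\{|x|\le r\})$ to $\D$, identifying each point of the former which lies in $L$ with its image under $\psi_i\circ G$. The result is a Riemann sphere. This gives a conformal embedding $h$ of a neighborhood of the closure of $\Omega=K_1^c$. The left side of $h(\eta)$ has a uniformizing map whose composition with $h$ is $\psi_i\circ G$.

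Apply Lemma~\ref{lem-support} and Rad\'o's theorem. With positive probability, $\cD$ has area less than $\eps$ and there is a conformal $G':\cA_L\cup\cD\to\D$ such that $\psi'=G'\circ G^{-1}$ is within $\delta$ of $\psi_i$ on the closure of $G(L\setminus K_1)$. This gives (N1).

By Schwarz reflection, $\psi'$ is also close to $\psi_i$ in $C^1(\mathbb S)$. So $u=\psi_i\circ g_0-\psi'\circ G\circ\eta$ satisfies $\|u\|_*\le C$ and $\|u\|_\infty\le C\delta$, where $C$ does not depend on $\delta$. By Lemma~\ref{lem-ext}, its harmonic extension to the original side $L$ has energy at most $C\delta^{1/2}$. This energy is a squared $H^{1/2}(\mathbb S)$ seminorm, so composition with the bi-Lipschitz map $\psi'$ changes it by a bounded factor. This gives (N2).
\end{proof}

\subsection{Controlling the welding from its two sides}

Let $A$ be the annulus between $\xi_0$ and $\iota(\xi_0)$, and let $W_0=\exp(\frac{\cc}2\Lambda^*(\mathbb S,A^c))$.

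\begin{lemma}\label{lem-weld}
Outside a null set the following holds. Suppose $(\cA_L,\cD_1)\in N_i^\eps$ and $(\cA_R,\cD_2)\in N_j^\eps$, as witnessed by a conformal map $G_L:L\to\D$ and an anticonformal map $G_R:R\to\D$. Then after a M\"obius change of embedding, as $\eps\to0$,
\[
G_L^{-1}\to\alpha_{ij}\quad\text{and}\quad G_R^{-1}\to\beta_{ij}\circ\iota\quad\text{on compact subsets of }\D,\qquad W\to W_0\,e^{-\frac{\cc}{24}I^L(\Gamma_{ij})},
\]
uniformly over all such configurations.
\end{lemma}

\begin{proof}
We drop the subscript $ij$. The maps $\phi_L=\alpha\circ G_L$ and $\phi_R=\beta\circ\iota\circ G_R$ take $L$ and $R$ conformally onto the inside and outside of $\Gamma$. Choose the embedding so that $\infty\in R$ and $\phi_R(x)=x+o(1)$ at $\infty$.

Let $u_0=\alpha\circ\psi_i\circ g_0=\beta\circ\psi_j\circ g_0$, so that $\|u_0\|_*<\infty$. Let $e_L$ and $e_R$ be the bounded harmonic functions on $L$ and $R$ with boundary values $u_0-\phi_L\circ\eta$ and $u_0-\phi_R\circ\eta$. Their energies tend to 0. Indeed, in the coordinate $G_L$ the first boundary function is $\alpha(x+u)-\alpha(x)=u\,B(x+u,x)$. Here $u$ is as in (N2) and $B$ is a fixed smooth function on $\mathbb S^2$, since $\alpha$ is analytic across $\mathbb S$. As $H^{1/2}\cap L^\infty$ is an algebra, this product is small in $H^{1/2}$. The same argument applies on $R$.

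Define $V(x)=\phi_L(x)+e_L(x)-x$ on $\ol L$ and $V(x)=\phi_R(x)+e_R(x)-x$ on $\ol R$. The two definitions agree on $\eta$, and $V$ is smooth at $\infty$. By Lemma~\ref{lem-ext} applied to $u_0$, we have $V\in W^{1,2}(\Ch)$. The Jacobian of such a function integrates to zero, and $\eta$ has zero area. Therefore
\[
\int|\partial V|^2=\int|\bar\partial V|^2=\int_L|\bar\partial e_L|^2+\int_R|\bar\partial e_R|^2\longrightarrow0 .
\]
So $\int_L|\phi_L'-1|^2$ and $\int_R|\phi_R'-1|^2$ tend to 0. By a change of variables, these are the squared $L^2$ norms of $(\phi_L^{-1})'-1$ inside $\Gamma$ and of $(\phi_R^{-1})'-1$ outside $\Gamma$.

It follows that $\phi_R^{-1}$ tends to the identity locally uniformly, and that each subsequential limit of $\phi_L^{-1}$ is a translation. The images of the two maps are disjoint, so this translation maps the inside of $\Gamma$ into its own closure. Hence it is the identity. This proves the first two limits.

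Let $h$ be the conformal map near $\ol A$ given by $\alpha\circ\psi_i$ inside $\mathbb S$ and by $\beta\circ\iota\circ\psi_j\circ\iota$ outside. By (N1), the loops $\xi_1,\xi_2$ converge uniformly to the two components of $\partial h(A)$. So each of $K_1,K_2,\ol L,\ol R$ eventually contains any given compact subset of the interior of a limiting closed Jordan domain, and lies in any given neighborhood of that domain. Almost every Brownian loop which hits a closed Jordan domain enters its interior. So the three terms in \eqref{eq-W} converge, by monotonicity of $\Lambda^*$ and dominated convergence. By inclusion--exclusion, the bracket in \eqref{eq-W} tends to $\Lambda^*(\Gamma,h(A)^c)$. Now apply \eqref{eq-E1}.
\end{proof}

Note that the constant $C_\eta$, which depends on both sides, does not enter the rate of convergence.

\subsection{Proof of Proposition~\ref{prop-key}}\label{sec-final}

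Fix a small $\eps$. Let $E$ be the set of $\cA_L$ which have area within $\eps$ of $t_0$ and satisfy $q_i(\cA_L)\ge\eps'$ for all $i$. By Lemma~\ref{lem-positive} we can choose $\eps'>0$ so that $H_L\cap\{\cA_L\in E\}$ has positive measure. Define
\begin{equation}\label{eq-test}
F_i(\cS_L)=\int1_{H_L}\,1_E(\cA_L)\,\frac{1_{N_i^\eps}(\cA_L,\cD_1)}{q_i(\cA_L)}\,O_i(Y\circ G_L^{-1})\,\SLE_L(d\xi_1).
\end{equation}
Here $G_L$ is a measurably chosen map witnessing $N_i^\eps$, and we also average over the marked point on $\xi_1$.

We check that $F_i$ is allowed in \eqref{eq-rp}. It is a function of $\cS_L$: the measure $\SLE_L$ is conformally invariant, $\mathcal B_y$ can be read from \eqref{eq-side}, and by (L2) the length measure on $\xi_1$ is determined by the area measure in $K_1$. It vanishes unless the area of $L$ is within $2\eps$ of $t_0$. To see that it is bounded, note that any two witnessing maps for the same $L$, even for different loops $\xi_1$, differ by a M\"obius map which is within $2\eps$ of the identity on $\mathbb S$. So in one coordinate all loops contributing to \eqref{eq-test} are close to $\psi_i(\xi_0)$. Such loops have bounded $\SLE_\D$-mass by (S1).

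By reflection positivity, the symmetric matrix $Q_{ij}^\eps=\int F_i(\cS_L)F_j(\cS_R)\,dP$ is positive semidefinite. We evaluate it by Lemma~\ref{lem-holes}. Given $\cA$ with $\cA_L,\cA_R\in E$, the functions $1_{N_i^\eps}/q_i$ and $1_{N_j^\eps}/q_j$ are probability densities for $\cD_1$ and $\cD_2$. On their supports $\mu(\Ch)=2t_0+O(\eps)$, and Lemma~\ref{lem-weld} applies. The matter is independent and M\"obius invariant, and the observables are bounded and continuous. So, writing $Q_{ij}$ for \eqref{eq-key},
\begin{equation}\label{eq-gram}
Q^\eps_{ij}=\mathfrak m[\cA_L,\cA_R\in E]\,(2t_0)^p\,W_0\,\big(Q_{ij}+o(1)\big)\qquad\text{as }\eps\to0 .
\end{equation}

It remains to show that $0<\mathfrak m[\cA_L,\cA_R\in E]<\infty$. Let $F\ge0$ be the function \eqref{eq-test} for $i=1$ with the constant observable 1. By the same computation, this mass is comparable to $\int F(\cS_L)F(\cS_R)\,dP$, which is finite. By the choice of $E$ and the comment after Lemma~\ref{lem-holes}, $F(\cS_L)>0$ with positive measure. So $\int F(\cS_L)F'(\cS_R)\,dP>0$ when $F'$ is the indicator that the area lies in a large enough compact interval. The Cauchy--Schwarz inequality for the form \eqref{eq-rp} then gives $\int F(\cS_L)F(\cS_R)\,dP>0$.

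By \eqref{eq-gram}, $(Q_{ij})$ is a limit of positive semidefinite matrices. \qed

\section{Open problems}

Lemma~\ref{lem-ext} uses the H\"older continuity of $\dd$, which is not available at $\gamma=2$.

\begin{prob}
Extend Proposition~\ref{prop-key} to critical LQG. With $d$ independent free fields, the proof of Theorem~\ref{thm-gff} gives $\cc\ge d$. So this would rule out critical LQG as the limit of the discretized string for $d\ge2$.
\end{prob}

\begin{prob}
Is the $\gamma$-LQG sphere reflection positive for every $\gamma$ in \eqref{eq-list}? If so, what information along the neck makes its two sides conditionally independent and identically distributed?
\end{prob}

\begin{prob}
Does Theorem~\ref{thm-quant} hold if one assumes only Gromov--Hausdorff--Prokhorov convergence?
\end{prob}

The two arc diagrams of a uniform meander are conditionally independent given its winding function \cite[Appendix B]{AG}, but reflection changes the sign of that function. So meanders satisfy only a twisted form of \eqref{eq-discrete}.

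\begin{prob}
Can this twisted symmetry be used to show that any LQG limit of uniform meanders has $\ccL=30$?
\end{prob}

\appendix

\section{The Loewner energy kernel and the Virasoro algebra}\label{sec-vir}

The computations here are classical in substance \cite{KY,BB}. We include them in the form needed above.

\begin{proof}[Proof of \eqref{eq-kernel}]
On complex $H^{1/2}(\mathbb S)$ modulo constants, consider the Hermitian form $\frac1{2\pi i}\oint\bar v\,du=\sum_nnu_n\bar v_n$. It is invariant under orientation-preserving diffeomorphisms. Let $H_+$ be the closed span of the positive modes, and let $H_f$ be the space of functions $u\circ f$ with $u$ holomorphic inside $f(\mathbb S)$ and of finite energy. The Faber polynomials of $f$ satisfy
\begin{equation}\label{eq-faber}
P_n(f(x))=x^n+n\sum_{m\ge1}b_{nm}x^{-m},
\end{equation}
so $H_f$ is the graph of $Z_f$ over $H_+$. In these coordinates the form pairs $H_f$ with $H_{f'}$ by the matrix $1-Z_{f'}^*Z_f$. Hence the right side of \eqref{eq-kernel} is $\det(\Pi^*\Pi)$, where $\Pi:H_f\to H_{f'}$ is the orthogonal projection for the form.

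This determinant is unchanged by composition with $\psi_{f'}^{-1}$, which takes $(H_f,H_{f'})$ to $(H_\beta,H_+)$ with $\beta=\beta_{ff'}$. So it equals $\det(1-Z_\beta^*Z_\beta)^{-1}$, and \eqref{eq-E2} concludes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-vir}]
Let $k_c(f,f')=\det(1-Z_{f'}^*Z_f)^{-c/2}$, with the branch given by the series for $\operatorname{tr}\log$. By \eqref{eq-kernel}, the hypothesis says that $|k_c|^2$ is positive semidefinite on $\cU_r$. The function $k_c$ is holomorphic in the coefficients $b$ of $f$ and antiholomorphic in the coefficients $b'$ of $f'$. For each $N$, the set $\cU_r$ contains a neighborhood of 0 in the variables $b_1,\dots,b_N$.

Apply a polynomial in the $\partial/\partial b_n$, and its conjugate in the $\partial/\partial\bar b_n'$, at $b=b'=0$. These derivatives annihilate $\ol{k_c}$, which equals 1 at the origin. So the matrix of Taylor coefficients of $k_c$ is positive semidefinite.

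Let $V_c$ be the Virasoro vacuum module of central charge $c$. It is generated by a vector $\Omega$ with $L_n\Omega=0$ for $n\ge-1$, and carries the Hermitian form with $\langle\Omega,\Omega\rangle=1$ and $L_n^*=L_{-n}$. Write $f$ formally as the time one flow of $-\sum_{n\ge2}t_nx^{1-n}\partial_x$. The change of variables between $t$ and $b$ is polynomial and triangular. Let $\mathcal G_f=\exp(\sum_{n\ge2}t_nL_{-n})$. We claim that as formal power series,
\begin{equation}\label{eq-vir}
k_c(f,f')=\langle\mathcal G_f\Omega,\mathcal G_{f'}\Omega\rangle .
\end{equation}

For $c=1$, use the Fock space with $[a_m,a_n]=m1_{m+n=0}$, $a_0=0$ and $[L_n,a_m]=-ma_{m+n}$. Write $a(\sum u_mx^m)=\sum u_ma_m$. Then $\mathcal G_fa(u)\mathcal G_f^{-1}=a(u\circ f)$. By \eqref{eq-faber}, $\mathcal G_f\Omega$ is annihilated by $a_n+n\sum_mb_{nm}a_{-m}$ for all $n\ge1$. Therefore
\[
\mathcal G_f\Omega=\exp\Big(-\frac12\sum_{n,m\ge1}b_{nm}a_{-n}a_{-m}\Big)\Omega .
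\]
The inner product of two such Gaussian vectors is $\det(1-Z_{f'}^*Z_f)^{-1/2}$, which is \eqref{eq-vir}. Tensor powers give \eqref{eq-vir} for all positive integers $c$. Each coefficient on either side is a polynomial in $c$, so \eqref{eq-vir} holds for all $c$.

By the Poincar\'e--Birkhoff--Witt theorem, the Taylor coefficients of $\mathcal G_f\Omega$ span $V_c$. So the form on $V_c$ is positive semidefinite, and the quotient by its kernel is a unitary highest weight representation of central charge $c$. By \cite{FQS}, such a representation with $c<1$ exists only if $c=1-\frac6{m(m+1)}$ for an integer $m\ge2$.
\end{proof}

\end{document}
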